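\documentclass[reqno]{amsart}

\usepackage{amssymb}

\newcommand{\df}{:=}
\newcommand{\iso}{\simeq}
\newcommand{\To}{\longrightarrow}
\newcommand{\sg}{\mathrm{sgn}}
\newcommand{\prim}{\mathrm{pr}}
\newcommand{\der}{\mathrm{d}}

\newcommand{\Aff}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathcal{R}}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\h}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

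\begin{document}

\title[Zeta functions of symmetric cubics]{Zeta functions of smooth cubic hypersurfaces with symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11G40, 14G10; Secondary 14C25, 14D05, 14J70, 20C30}

\begin{abstract} We prove the Hasse-Weil conjecture (meromorphic continuation and functional equation) for every smooth cubic hypersurface defined by a symmetric polynomial over a totally real field, in every dimension, and for the quartics with hyperoctahedral symmetry. The symmetric cubics of a given dimension move in a pencil, whose connected monodromy group is shown to be a product of full symplectic or orthogonal groups. Tate's conjectures on algebraic cycles and, over totally real fields, on poles are deduced for all but finitely many parameters of bounded degree. \end{abstract}

\maketitle

Let $X$ be a smooth projective hypersurface of dimension $n$ over a number field. The only factor of its zeta function that is not a shifted Dedekind zeta function is the $L$-function of the primitive cohomology $\h^n_\prim(X)$. The Hasse-Weil conjecture, in the precise form given by Serre \cite{Serre}, predicts that this function continues to the whole plane and satisfies a functional equation. Its degree grows exponentially with $n$, and a natural way to get hold of it is to break it up by a group of automorphisms. For a Fermat hypersurface the pieces are Hecke characters \cite{Weil}. For the Dwork quintic threefolds they are potentially automorphic, as shown by Barnet-Lamb \cite{BL}.

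Ch\^enevert \cite{Ch} computed the character of a finite group of projective transformations on each Hodge piece of $\h^n_\prim(X)$, and singled out the hypersurfaces that are stable under the symmetric groups $S_{n+2}$ and $S_{n+3}$. The Galois representations of such hypersurfaces are the subject of his thesis \cite{thesis}, which follows work of Livn\'e \cite{Livne} on cubic exponential sums. We establish their expected analytic properties in degree three (Theorem \ref{th_HW}):
\begin{quote} A smooth cubic hypersurface of any dimension, defined by a symmetric polynomial over a totally real field, has a zeta function with meromorphic continuation and the conjectured functional equation. \end{quote}
The same holds for quartics invariant under signed permutations, and for the totally real twists of both families.

These hypersurfaces are far from having complex multiplication. With at most one exception up to isomorphism, the smooth symmetric cubics of dimension $n$ belong to the pencil
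$$ X_t : \quad x_1^3 + \cdots + x_{n+2}^3 = t \, (x_1 + \cdots + x_{n+2})^3. $$
We show that its connected monodromy group is as large as the symmetries and the cup product allow (Theorem \ref{th_monodromy}). As a result, if $n = 7$ or $n \geq 9$, the cohomology of most $X_t$ cannot be built from that of abelian varieties. We know of no earlier family of smooth hypersurfaces of unbounded dimension with this property for which the Hasse-Weil conjecture has been proved.

The last section combines the two theorems with a construction of algebraic cycles. For all but finitely many algebraic numbers $t$ of bounded degree, the Tate classes of $X_t$ are algebraic, and over totally real fields they are counted by the pole of the $L$-function (Theorem \ref{th_Tate}). Thus both conjectures of \cite{Tate} hold for these hypersurfaces.

The automorphic input is entirely due to Patrikis and Taylor \cite{PT}. Their theorem applies to self-dual motives whose Hodge numbers are at most $1$, and our contribution to Theorem \ref{th_HW} is to show that the \emph{whole} primitive cohomology splits into such motives. The strategy of applying \cite{PT} to a motive cut out by a symmetric group is that of Fres\'an, Sabbah and Yu \cite{FSY} for Kloosterman moments. The single member $X_1$, which carries an action of $S_{n+3}$, is governed by the moments of Airy sums. Their Hodge numbers are computed in \cite{SY, Qin} and their Galois representations are studied in \cite{Chuang}, so we claim no novelty for that member. The method gives meromorphic continuation only, and it does not reach general symmetric hypersurfaces of degree at least four, whose isotypic pieces have larger Hodge numbers.

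Throughout, $n \geq 1$ and $N \df n + 2$, and $p_k \df x_1^k + \cdots + x_N^k$.

\section{Multiplicities in the Hodge decomposition}

In this section we work over $\CC$, and show that no irreducible representation occurs twice in a Hodge piece of the hypersurfaces under consideration.

\subsection*{Jacobian rings}

Let $f$ be a form of degree $d$ in $N$ variables defining a smooth hypersurface $X$. Let $R = \bigoplus_k R_k$ be the quotient of the polynomial ring by the partial derivatives of $f$, and $\Omega$ the contraction of $\der x_1 \wedge \cdots \wedge \der x_N$ with the Euler vector field. By Griffiths' theory \cite[Ch. 6]{Voisin}, the map $P \mapsto \Res (P \, \Omega / f^{q+1})$ induces an isomorphism
\begin{equation} \label{Griffiths} R_{(q+1)d - N} \otimes \CC \Omega \iso \h^{n-q,q}_\prim(X). \end{equation}
It commutes with every linear transformation preserving $f$. If $f$ depends on a parameter $t$, the Gauss-Manin connection induces a map $\theta : \h^{p,q}_\prim \to \h^{p-1,q+1}_\prim$, which is a nonzero multiple of multiplication by $\partial f / \partial t$.

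For a finite linear group $G$, the character of $\h^{p,q}_\prim(X)$ is the same for all smooth $G$-invariant forms of degree $d$. This is contained in \cite[Th. 2.2]{Ch}, and also follows from the connectedness of the space of these forms. When $G$ preserves the Fermat form $p_d$, we may therefore compute with
$$ R = \CC[x_1, \ldots, x_N] / (x_1^{d-1}, \ldots, x_N^{d-1}). $$

\subsection*{Symmetric cubics}

For $0 \leq j \leq N/2$, let $V_j$ be the Specht module of $S_N$ over $\QQ$ attached to the partition $(N-j, j)$. It is spanned by the conjugates of
$$ P_j \df (x_1 - x_2)(x_3 - x_4) \cdots (x_{2j-1} - x_{2j}), $$
and has dimension $\binom{N}{j} - \binom{N}{j-1}$. Put $U_j \df V_j \otimes \sg$. For a smooth symmetric cubic $X$, define the rational Hodge structure
$$ M_j \df \Hom_{S_N} \big( U_j, \h^n_\prim(X, \QQ) \big). $$

\begin{proposition} \label{prop_cubic}

We have $\h^n_\prim(X, \QQ) = \bigoplus_j U_j \otimes M_j$, and for $p + q = n$,
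$$ \dim M_j^{p,q} = \begin{cases} 1 & \text{if } 3 \, |p - q| \leq N - 2j, \\ 0 & \text{otherwise.} \end{cases} $$

\end{proposition}

\begin{proof}

The Jacobian ring of the Fermat cubic is the $N$-th tensor power of the two-dimensional space $\CC[x]/(x^2)$, and multiplication by $p_1$ is the raising operator for the diagonal action of $\mathfrak{sl}_2$. Schur-Weyl duality \cite[\S 6.1]{FH} gives
\begin{equation} \label{SW} R \iso \bigoplus_{j} V_j \otimes \CC[p_1] / (p_1^{N - 2j + 1}), \end{equation}
with $V_j$ placed in degree $j$. Hence $V_j$ occurs once in $R_k$ if $|2k - N| \leq N - 2j$, and does not occur otherwise. For $k = 3(q+1) - N$ we have $2k - N = 3(q - p)$. Since $S_N$ acts on $\Omega$ by the sign character, the statement follows from (\ref{Griffiths}). \end{proof}

The Hodge types of $M_j$ are thus consecutive, and its rank is
\begin{equation} \label{rank} r_j = \begin{cases} 2 \lfloor (N - 2j)/6 \rfloor + 1 & \text{for $n$ even}, \\ 2 \lfloor (N - 2j + 3)/6 \rfloor & \text{for $n$ odd}. \end{cases} \end{equation}
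For cubic fourfolds, for instance, the decomposition reads $22 = 1 \cdot 3 + 5 + 9 + 5$.

\subsection*{Hyperoctahedral quartics}

Let $B_N \df \{\pm 1\}^N \rtimes S_N$ act by signed permutations. Its invariant quartic forms are the linear combinations of $p_4$ and $p_2^2$.

\begin{proposition} \label{prop_quartic}

If $X$ is a smooth hypersurface defined by a $B_N$-invariant quartic form, each $\h^{p,q}_\prim(X)$ is a multiplicity-free representation of $B_N$.

\end{proposition}

\begin{proof}

It suffices to treat the graded pieces $R_k$ of the Jacobian ring of $p_4$. For $I \subseteq \{1, \ldots, N\}$, let $R_{k,I}$ be the span of the monomials in $R_k$ in which $x_i$ has exponent $1$ exactly when $i \in I$. These are the eigenspaces of $\{\pm 1\}^N$, so
$$ \End_{B_N}(R_k) = \prod_{I} \End_{S_I \times S_{I^c}} (R_{k,I}), $$
with one subset $I$ of each cardinality. The other exponents are $0$ or $2$. Thus $R_{k,I}$, if nonzero, is the permutation representation on the subsets of $I^c$ of cardinality $(k - |I|)/2$. It is multiplicity-free by (\ref{SW}), so the algebra above is commutative. \end{proof}

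Permutations alone do not suffice in degree four. For the Fermat quartic surface, the monomial basis of $R_4$ consists of three orbits of $S_4$, so the sign character occurs three times in $\h^{1,1}_\prim$.

\section{Zeta functions}

From now on $F$ denotes a totally real number field. For a smooth projective variety $Y$ over $F$, we write $L(\h^n(Y), s)$ for the product of Serre's local factors \cite{Serre} at the finite places, and $\Lambda(\h^n(Y), s)$ for the product at all places.

\subsection*{Compatible systems}

We use the terminology of \cite[\S 5.1]{BLGGT}. A \emph{weakly compatible system} $\RR$ over $F$ is a family of continuous semisimple representations $\rho_\lambda$ of $\Gal(\overline{F}/F)$, indexed by the finite places $\lambda$ of a coefficient number field, with the following properties. There is a finite set $S$ of places of $F$ such that, $\ell$ being the residue characteristic of $\lambda$:
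\begin{itemize}
\item at $v \notin S$ prime to $\ell$, the representation $\rho_\lambda$ is unramified, and the characteristic polynomial of Frobenius is defined over the coefficient field and is independent of $\lambda$;
\item at $v \mid \ell$ it is de Rham, and crystalline if $v \notin S$, with labelled Hodge-Tate weights independent of $\lambda$.
\end{itemize}
The system is \emph{regular} if the weights with a given label are distinct. It is \emph{pure of weight $w$} if the Frobenius eigenvalues outside $S$ are Weil numbers of weight $w$, and the weights with complex conjugate labels are exchanged by $h \mapsto w - h$. It is \emph{totally odd and polarized} if the $\rho_\lambda$ preserve nondegenerate bilinear forms up to a compatible system of multipliers, the forms being either symmetric with totally even multipliers or alternating with totally odd multipliers.

\begin{theorem}[Patrikis-Taylor {\cite[Th. 2.1, Cor. 2.2]{PT}}] \label{th_PT}

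Let $\RR$ be a weakly compatible system over $F$ which is regular, pure of weight $w$, totally odd and polarized.
\begin{enumerate}
\item Over some finite totally real Galois extension of $F$, the system $\RR$ is a direct sum of systems attached to regular algebraic cuspidal automorphic representations of general linear groups.
\item At every finite place $v$, the Frobenius-semisimple Weil-Deligne representation of $\rho_\lambda$, for $\lambda$ of residue characteristic prime to $v$, is independent of $\lambda$ and pure of weight $w$.
\item The completed $L$-function of $\RR$ is meromorphic on $\CC$, and
$$ \Lambda(\RR, s) = \varepsilon(\RR, s) \, \Lambda(\RR^\vee, 1 - s). $$
\end{enumerate}

\end{theorem}

No irreducibility is assumed here, which is what allows us to treat every member of our families.

\subsection*{Meromorphic continuation}

Let a finite group $G$ act on $X$ over $F$. By a \emph{totally real twist} of $X$ we mean its twist by a homomorphism $c : \Gal(E/F) \to G$, where $E/F$ is a finite Galois extension and $E$ is totally real. This includes $X$ itself.

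\begin{theorem} \label{th_HW}

Let $X \subset \PP^{n+1}_F$ be a smooth hypersurface defined by an $S_N$-invariant cubic form or by a $B_N$-invariant quartic form, and let $Y$ be a totally real twist of $X$. Then all the local factors of $L(\h^n(Y), s)$ are independent of the auxiliary prime $\ell$, the function $\Lambda(\h^n(Y), s)$ is meromorphic on $\CC$, and
$$ \Lambda(\h^n(Y), s) = \varepsilon(s) \, \Lambda(\h^n(Y), n + 1 - s), $$
where $\varepsilon(s)$ is the product of the local constants.

\end{theorem}

\begin{proof}

The non-primitive part is zero or contributes a shifted Dedekind zeta function, so we only consider $\h^n_\prim$. Let $G$ be $S_N$ or $B_N$. Every irreducible representation $U$ of $G$ is defined over $\QQ$, and we have a decomposition of Galois modules
$$ \h^n_\prim(X_{\overline{F}}, \QQ_\ell) = \bigoplus_U U \otimes M_{U,\ell}, \qquad M_{U,\ell} \df \Hom_G \big( U, \h^n_\prim(X_{\overline{F}}, \QQ_\ell) \big). $$
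We check that the semisimplifications of the $M_{U,\ell}$ form a system $\RR_U$ to which Theorem \ref{th_PT} applies.

Let $S$ be a finite set of places outside which the equation of $X$ has smooth reduction. For $v \notin S$ prime to $\ell$, with geometric Frobenius $\phi_v$, and for $k \geq 1$,
$$ \tr(\phi_v^k, M_{U,\ell}) = \frac{1}{|G|} \sum_{g \in G} \tr(g^{-1}, U) \, \tr \big( g \phi_v^k, \h^n_\prim(X_{\overline{F}}, \QQ_\ell) \big). $$
Each $g \phi_v^k$ acts as the Frobenius of a twist of the reduction of $X$. By the Lefschetz trace formula, its trace on the primitive cohomology is an integer independent of $\ell$. The characteristic polynomial of $\phi_v$ on $M_{U,\ell}$ is therefore rational and independent of $\ell$. Its roots have weight $n$ by \cite{Weil1}.

By the comparison theorems \cite{Faltings}, which are functorial, $M_{U,\ell}$ is de Rham at the places above $\ell$ and crystalline at those outside $S$. For each label, the multiplicity of the Hodge-Tate weight $p$ is that of $U$ in $\h^{p,n-p}_\prim(X)$. It is at most $1$ by Propositions \ref{prop_cubic} and \ref{prop_quartic}, and it is unchanged under $p \mapsto n - p$ because $U$ is real. Thus $\RR_U$ is weakly compatible, regular and pure of weight $n$.

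The representation $U$ carries an invariant symmetric form, which is its only invariant bilinear form up to scaling. The cup product on $U \otimes M_{U,\ell}$ is consequently the tensor product of this form with a perfect Galois-equivariant pairing
$$ M_{U,\ell} \times M_{U,\ell} \To \QQ_\ell(-n). $$
This pairing is $(-1)^n$-symmetric, and every complex conjugation acts on $\QQ_\ell(-n)$ by $(-1)^n$. The semisimplification carries a pairing of the same kind. So $\RR_U$ is totally odd and polarized, and $\RR_U^\vee \iso \RR_U(n)$.

Passing to the semisimplification does not change the local factors. Indeed, by Theorem \ref{th_PT}(2), the Weil-Deligne representation of $M_{U,\ell}$ at $v \nmid \ell$ is a successive extension of pure ones of weight $n$, hence is pure. A pure Weil-Deligne representation is determined, up to Frobenius-semisimplification, by the semisimplification of the underlying representation of the Weil group \cite[Lemma 1.4]{TY}. The theorem follows for $Y = X$, since
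$$ \Lambda(\h^n_\prim(X), s) = \prod_U \Lambda(\RR_U, s)^{\dim U}. $$

For the twist by $c$, the primitive cohomology is $\bigoplus_U (U \circ c) \otimes M_{U,\ell}$, whose local factors are again independent of $\ell$. By Brauer's theorem, $U \circ c = \sum_i a_i \Ind_{F_i}^F \psi_i$ for some integers $a_i$, intermediate fields $F_i$ of $E/F$, and characters $\psi_i$ of $\Gal(E/F_i)$. The fields $F_i$ are totally real, and twisting by $\psi_i$ multiplies the multiplier by the totally even character $\psi_i^2$. Hence Theorem \ref{th_PT} applies to $\RR_U|_{F_i} \otimes \psi_i$. We conclude by the inductivity of completed $L$-functions and of global constants, and the self-duality of $U \circ c$. \end{proof}

For example, let $K$ be a totally real number field of degree at least $3$, and let $t \in \QQ$. The theorem applies to the hypersurface $\tr_{K/\QQ}(x^3) = t \, \tr_{K/\QQ}(x)^3$ in the projective space of the $\QQ$-vector space $K$, whenever it is smooth.

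\section{Monodromy of the symmetric pencil}

We return to complex cubics, and study how the Hodge structures $M_j$ vary.

\subsection*{Singular fibres}

A smooth symmetric cubic has an equation $f = a p_3 + b p_1 p_2 + c p_1^3$ with $a \neq 0$. Writing $x_i = y_i + z$ with $\sum y_i = 0$, we find
$$ f = a \, p_3(y) + (3a + Nb) \, z \, p_2(y) + c' z^3 $$
for some constant $c'$. The smooth forms with $3a + Nb = 0$ give at most one hypersurface up to isomorphism. In all other cases, rescaling $z$ turns $f$ into a multiple of
$$ f_t \df p_3 - t \, p_1^3. $$
Let $X_t$ be the hypersurface $f_t = 0$. Its singular points satisfy $x_i^2 = t \, p_1^2$ for all $i$. It follows that $X_t$ is singular exactly when $t$ is one of the numbers
$$ t_k \df (N - 2k)^{-2}, \qquad 0 \leq k < N/2. $$
For $t = 1$, this recovers the case $d = 3$ of \cite[Th. 2.6]{Ch}.

The singular points $e_I$ of $X_{t_k}$ are indexed by the subsets $I$ of cardinality $k$: the $i$-th coordinate of $e_I$ is $-1$ for $i \in I$, and $1$ otherwise. The Hessian matrix of $f_{t_k}$ at $e_I$ differs from an invertible diagonal matrix by a matrix of rank one, so $e_I$ is a node. In the affine chart $p_1 = 1$, where $X_t$ is the level set $p_3 = t$, it is a nondegenerate critical point of $p_3$.

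The $M_j$ form variations of Hodge structure over $B \df \Aff^1 \setminus \{ t_k \}$. We denote by $T_k$ the monodromy along a simple loop around $t_k$.

\begin{lemma} \label{lemma_PL}

Suppose that $r_j \geq 2$. Then $T_j - 1$ has rank one on $M_j$, and vanishes on $M_i$ for $i > j$.

\end{lemma}

\begin{proof}

Note that $j < N/2$ by (\ref{rank}). For $|I| = j$, let $\delta_I(t)$ be the vanishing cycle at $e_I$, and let $\omega$ be a constant volume form on the chart $p_1 = 1$. By the Morse lemma and a rescaling of the variables, for every polynomial $P$ on this chart there is a convergent expansion
\begin{equation} \label{period} \int_{\delta_I(t)} \frac{P \, \omega}{\der p_3} = \gamma \, (t - t_j)^{(n-1)/2} \big( P(e_I) + O(t - t_j) \big), \end{equation}
where the constant $\gamma \neq 0$ does not depend on $P$.

Let $D$ be the vector space with basis the $\delta_I$, on which $S_N$ acts by signed permutations. The form $\omega$ transforms by the sign character. Taking $P = 1$ in (\ref{period}), we see that the stabilizer of $I$ acts on $\delta_I$ by the sign character as well. By (\ref{SW}),
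$$ D \iso \Ind_{S_j \times S_{N-j}}^{S_N} \sg \iso U_0 \oplus \cdots \oplus U_j. $$
Let $u : D \to \h^n_\prim(X_t, \QQ)$ be the natural equivariant map, and let $u^*$ be its adjoint, given by $u^*(\alpha) = \sum_I \langle \alpha, \delta_I \rangle \, \delta_I$. The Picard-Lefschetz formula reads $T_j - 1 = \pm u u^*$. Thus $T_j - 1$ vanishes on $M_i$ for $i > j$, and has rank one on $M_j$ provided that $u$ does not vanish on $U_j$.

Since $r_j \geq 2$, there is a Hodge type $(p,q)$ of $M_j$ with $q \leq (n-1)/2$. Put $k = 3(q+1) - N$, so that $k \geq j$, and let $P = P_j \, p_1^{k-j}$. The class $\Res (P \, \Omega / f_t^{q+1})$ lies in the $U_j$-isotypic part of the cohomology. Its integral over $\delta_I(t)$ is a nonzero multiple of the $q$-th derivative of (\ref{period}) with respect to $t$. For $I = \{2, 4, \ldots, 2j\}$ we have $P(e_I) \neq 0$, and this derivative is not identically zero because $q \leq (n-1)/2$. So the class of $\delta_I$ has a nonzero $U_j$-component. \end{proof}

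\subsection*{The Fermat fibre}

The second ingredient comes from the smooth fibre $X_0$.

\begin{lemma} \label{lemma_irred}

If $M_j \neq 0$, every subgroup of finite index of $\pi_1(B, 0)$ acts irreducibly on $M_j \otimes \CC$.

\end{lemma}

\begin{proof}

At $t = 0$, the map $\theta$ is multiplication by $p_1^3$, up to nonzero constants. By (\ref{SW}), it is an isomorphism between any two consecutive nonzero Hodge pieces of $M_j$. It is therefore a nilpotent endomorphism of $M_j \otimes \CC = \bigoplus M_j^{p,q}$ with a single Jordan block, and its commutant is $\CC[\theta]$.

Let $A$ be the commutant of the given subgroup in $\End(M_j \otimes \CC)$. We apply two theorems of Deligne \cite[\S\S 4.1--4.2]{Hodge2} on the corresponding finite cover of $B$. First, the monodromy representation is semisimple, so $A$ is a semisimple algebra. Second, by the theorem of the fixed part, $A$ is spanned by flat endomorphisms which have one and the same Hodge type $(a, -a)$ at every point. Such an endomorphism shifts the Hodge filtration and commutes with the connection, hence commutes with $\theta$. So $A$ is a semisimple subalgebra of the local algebra $\CC[\theta]$, which forces $A = \CC$. \end{proof}

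\subsection*{The monodromy group}

As in the proof of Theorem \ref{th_HW}, the cup product induces a $(-1)^n$-symmetric form on $M_j$. Let $G_j$ be $\Sp(M_j)$ for $n$ odd, and $\SO(M_j)$ for $n$ even. By (\ref{rank}), the orthogonal groups have odd degree. Thus $G_j$ is trivial if $r_j \leq 1$, and has an absolutely simple Lie algebra otherwise.

\begin{theorem} \label{th_monodromy}

The identity component of the Zariski closure of the image of $\pi_1(B)$ in $\GL(\h^n_\prim(X_t, \QQ))$ is $\prod_j G_j$.

\end{theorem}

\begin{proof}

Let $\Gamma$ be this closure, taken over $\CC$. Its identity component $\Gamma^\circ$ is contained in $\prod_j G_j$. Fix $j$ with $r_j \geq 2$, and let $\mathfrak{g}$ be the Lie algebra of the image of $\Gamma^\circ$ in $G_j$. It acts irreducibly by Lemma \ref{lemma_irred} and consists of endomorphisms of trace zero, so it is semisimple. By Lemma \ref{lemma_PL}, it is normalized by a pseudo-reflection. An irreducible semisimple linear Lie algebra normalized by a pseudo-reflection is a full special linear, symplectic or orthogonal Lie algebra \cite[Th. 1.4, 1.5]{Katz}. Since $\mathfrak{g}$ preserves the form on $M_j$, and preserves no other up to scaling, it is the Lie algebra of $G_j$.

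Now let $\Gamma_j$ be the kernel of the action of $\Gamma$ on $\bigoplus_{i > j} M_i$. It is a normal subgroup, and it contains $T_j$ by Lemma \ref{lemma_PL}. Its image in $\GL(M_j)$ is normalized by $G_j$, and contains the commutators $[T_j, g]$ for $g \in G_j$. These are not all trivial, as $T_j$ is not a scalar on $M_j$. Since $G_j$ is connected, the image has positive dimension, and by simplicity it contains $G_j$. Summing over $j$ gives $\dim \Gamma \geq \sum_j \dim G_j$. \end{proof}

\section{Algebraic cycles}

By Theorem \ref{th_monodromy}, the classes with finite monodromy orbit are those of the pieces with $r_j = 1$. We show that they are algebraic, and draw the arithmetic consequences.

\subsection*{Linear subspaces}

Suppose that $n = 2m$. By (\ref{rank}), we have $r_j = 1$ exactly when $j$ is $m - 1$, $m$ or $m + 1$.

\begin{proposition} \label{prop_planes}

For every $t \in B$, the subspace $\bigoplus_{j \geq m-1} U_j \otimes M_j$ of $\h^n_\prim(X_t, \QQ)$ lies in the span of the primitive parts of the classes of $m$-planes contained in $X_t$.

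\end{proposition}

\begin{proof}

Let $h$ be the hyperplane class. The primitive part of the class of an $m$-plane $L \subset X_t$ is $L_\prim = [L] - h^m/3$. If two such planes $L$ and $L'$ meet in dimension $s \geq 0$, their excess normal bundle has total Chern class $(1 + h)^{s+1}/(1 + 3h)$, whose term of degree $s$ is $(1 - (-2)^{s+1}) \, h^s/3$. By the excess intersection formula,
\begin{equation} \label{excess} L_\prim \cdot L'_\prim = - \tfrac{1}{3} (-2)^{s+1}. \end{equation}
This also holds for disjoint planes, with $s = -1$.

Cut $X_t$ by the $m - 1$ equations
$$ x_5 + x_6 = x_7 + x_8 = \cdots = x_{N-1} + x_N = 0. $$
The result is a cone, with vertex of dimension $m - 2$, over the cubic surface $\Sigma_t$ defined by $f_t$ in the variables $x_1, \ldots, x_4$. This surface is smooth, since $t \neq 1/4, 1/16$. The cones over its $27$ lines are $m$-planes in $X_t$. Let $W$ be the span of their primitive classes. The group $S_4$ permutes these planes, and the group $S_2^{m-1}$ generated by $(5 \, 6), \ldots, (N-1 \ N)$ preserves each of them.

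By (\ref{excess}), the Gram matrix of these $27$ classes is $(-2)^{m-1}$ times that of the primitive classes of the lines. So the quotient of $W$ by its radical is isomorphic to $\h^2_\prim(\Sigma_t, \QQ)$ as a representation of $S_4$. By Proposition \ref{prop_cubic}, this is $U'_0 \oplus U'_1 \oplus U'_2$, where the primes refer to the case of four variables.

The Young diagram of $U_j$ has two columns, of lengths $N - j$ and $j$. By Pieri's rule, taking invariants under a transposition removes one box from each column. The invariants of $S_2^{m-1}$ in $U_j$ therefore form the representation $U'_{j-m+1}$ of $S_4$, and vanish if $j < m - 1$. It follows that the $S_N$-module generated by $W$ contains $U_{m-1}$, $U_m$ and $U_{m+1}$. Each of them occurs only once in the primitive cohomology. \end{proof}

\begin{corollary} \label{cor_invariants}

For every $t \in B$, the invariants of $\prod_j G_j$ in the rational cohomology of $X_t$ are algebraic. If $n$ is odd, the same holds for all powers of $X_t$.

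\end{corollary}

\begin{proof}

The first statement is Proposition \ref{prop_planes}. For $n$ odd, the first fundamental theorem for the symplectic groups \cite[App. F]{FH} shows that the invariant tensors on $\h^n_\prim$ are generated by those of order two. These correspond to the commutant $\prod_{r_j > 0} \End(U_j)$, which is the image of $\QQ[S_N]$. They are thus spanned by the primitive parts of the graphs of permutations. \end{proof}

The Hodge classes of a very general fibre have finite monodromy orbits. The Hodge conjecture therefore holds for a very general $X_t$, and for all its powers when $n$ is odd.

\subsection*{The conjectures of Tate}

The pencil and the curve $B$ are defined over $\QQ$. We shall use the following theorem of Cadoret and Tamagawa \cite[II, Th. 1.1]{CT}. Consider the action of the arithmetic fundamental group of a smooth curve over a number field on the $\ell$-adic cohomology of a smooth proper family. Among the closed points of bounded degree, all but finitely many have a Galois image that is open in the image of the fundamental group.

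\begin{theorem} \label{th_Tate}

Fix $n$, a prime $\ell$ and an integer $e$. For all but finitely many algebraic numbers $t \in B$ of degree at most $e$, the following holds over every number field $K$ containing $t$.
\begin{enumerate}
\item The action of $\Gal(\overline{K}/K)$ on the $\ell$-adic cohomology of $X_t$ is semisimple, and for every $i$ the invariants in $\h^{2i}(X_{t, \overline{K}}, \QQ_\ell(i))$ are spanned by classes of cycles defined over $K$. If $n$ is odd, the same is true of all powers of $X_t$.
\item If $K$ is totally real and $n = 2m$, the order of the pole of $L(\h^n(X_t), s)$ at $s = m + 1$ is the rank of the group of cycles of codimension $m$ defined over $K$, modulo homological equivalence.
\item If $n = 7$ or $n \geq 9$, the representation $\h^n(X_{t, \overline{K}}, \QQ_\ell)$ does not belong to the Tannakian category generated by the Tate modules of abelian varieties over $K$.
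\end{enumerate}

\end{theorem}

\begin{proof}

Discard the finitely many values of $t$ given by the theorem just quoted, and write $M_{j,\ell}$ for the $\ell$-adic realization of $M_j$ at $t$. The image of any open subgroup of $\Gal(\overline{K}/K)$ then contains a subgroup of finite index of the geometric monodromy group. By Theorem \ref{th_monodromy}, its Zariski closure contains $\prod_j G_j$. In particular, each nonzero $M_{j,\ell}$ is absolutely irreducible under every open subgroup, which gives semisimplicity. A Galois-invariant class is fixed by $\prod_j G_j$, so it is a combination of classes of cycles over $\overline{K}$ by Corollary \ref{cor_invariants}. Averaging over the conjugates of these cycles proves (1).

For (2), write
$$ \h^n(X_{t, \overline{K}}, \QQ_\ell) = A(-m) \oplus \bigoplus_{j < m-1} U_j \otimes M_{j,\ell}. $$
By Proposition \ref{prop_planes} and the irreducibility just noted, $A$ is the span of all cycle classes. It is an Artin representation, so $L(A, s - m)$ has a pole at $m + 1$ whose order is the dimension of the invariants in $A$. This dimension is the rank in the statement. It remains to see that $L(M_j, s)$ has neither a zero nor a pole at $m + 1$ for $j < m - 1$.

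By Theorem \ref{th_PT}(1) and irreducibility, there is a totally real Galois extension $K'/K$ over which $M_{j,\ell}$ is attached to a single cuspidal representation of $\GL_{r_j}$. By solvable descent \cite[Lemma 2.2.2]{BLGGT}, the same holds over each intermediate field $K_i$ for which $\Gal(K'/K_i)$ is solvable. Brauer's theorem writes the trivial character of $\Gal(K'/K)$ as $\sum_i a_i \Ind_{K_i}^K \psi_i$ with such fields $K_i$, whence
$$ L(M_j, s) = \prod_i L(M_j|_{K_i} \otimes \psi_i, s)^{a_i}. $$
Each $L$-function on the right is that of a cuspidal representation of $\GL_{r_j}$, with $r_j \geq 3$. It is entire, and does not vanish on the edge $\operatorname{Re} s = m + 1$ of the critical strip \cite{JS}. This proves (2).

Finally, suppose that $n = 7$ or $n \geq 9$, so that $r_0 \geq 4$ by (\ref{rank}). To a Galois representation, attach the Lie algebra of the Zariski closure of its image, with the adjoint action. For the Tate module of an abelian variety, this Lie algebra has Hodge-Tate weights in $\{-1, 0, 1\}$. For an object of the category that the Tate module generates, it is a quotient of the former, so the same bound holds. For $M_{0,\ell}$, it contains the Lie algebra of $G_0$. The weights of $M_{0,\ell}$ are $r_0$ consecutive integers, so that Lie algebra has the weight $r_0 - 1$ in the symplectic case and $r_0 - 2$ in the orthogonal case. Both exceed $1$, which proves (3). \end{proof}

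For $n = 2m$ and $t$ as in the theorem, the group of cycles of codimension $m$ on $X_t$ over $\overline{\QQ}$, modulo homological equivalence, thus has rank exactly
$$ 1 + \binom{2m+2}{m+1} - \binom{2m+2}{m-2}. $$

\end{document}
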